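\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,chngcntr}
\counterwithin{section}{part}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\newtheorem*{Rem}{Remark}
\newtheorem*{Exa}{Example}
\newcommand{\ddd}{\stackrel{\rm def}{=}}
\newcommand{\n}{{\vec n}}
\newcommand{\m}{{\vec m}}
\newcommand{\vc}{{\vec c}}
\newcommand{\e}{{\vec e}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\ic}{\mathrm i}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[A Killip--Simon theorem for Angelesco systems]{A Killip--Simon theorem for Angelesco systems and their Jacobi matrices on trees}
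\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize square-summable convergence of the recurrence coefficients of an Angelesco system of $d\ge2$ measures. The Jacobi matrix that the system generates on a tree is an $\ell^2$ perturbation of an explicit model along almost every branch if and only if each measure satisfies the Killip--Simon conditions. We also find the necessary and sufficient condition for an individual direction. It reflects the pushing effect: the quasi-Szeg\H{o} and Lieb--Thirring conditions appear at the hard edges, and the full Szeg\H{o} condition appears at the soft ones.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part*{Introduction}

Aptekarev, Denisov, and Yattselev \cite{ady1} showed that the multiple orthogonal polynomials (MOPs) of an Angelesco system give rise to a bounded self-adjoint Jacobi matrix on a rooted tree. For two analytic weights, they found its essential spectrum in \cite{ady2}. Denisov and Yattselev \cite{dy} then treated two general measures and expressed the spectral measures and generalized eigenfunctions of this operator through the MOPs. The classical theory of Jacobi matrices goes further. It contains theorems that make a decay property of the coefficients \emph{equivalent} to a property of the measure. We prove a result of this kind, an analog of the Killip--Simon theorem, for Angelesco systems with any number of measures.

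The remainder of the introduction reviews the classical theorem, the relevant work on MOPs, and the construction of the operators on trees. Part~\ref{p1} contains the statements of our results. In Part~\ref{p2}, we derive a sum rule for every direction in the lattice of multi-indices and prove that it is coercive. Part~\ref{p3} completes the proofs.

\section*{Classical Jacobi matrices}

Let $\mu$ be a measure with infinite compact support in $\R$, and let $\mu'$ be the density of its absolutely continuous part. Its monic orthogonal polynomials satisfy $xP_n=P_{n+1}+b_nP_n+a_nP_{n-1}$. Given $\Delta=[\alpha,\beta]$, Killip and Simon \cite{ks} proved that the sequences $a_n-(\beta-\alpha)^2/16$ and $b_n-(\alpha+\beta)/2$ are square summable if and only if
\begin{equation}\label{KS}
\int_\Delta\log\mu'(x)\sqrt{(x-\alpha)(\beta-x)}\,dx>-\infty,\qquad
\sum_{E\in\supp\mu\setminus\Delta}\operatorname{dist}(E,\Delta)^{3/2}<\infty.
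\end{equation}
These are the \emph{quasi-Szeg\H{o}} and \emph{Lieb--Thirring} conditions. The proof combines a sum rule whose terms have a fixed sign with the semicontinuity of entropy. The theorem was extended to periodic and finite gap Jacobi matrices in \cite{dks,yu}. Sum rules that treat the two endpoints differently appear in \cite{sz}, and their relation to equilibrium measures is explained in \cite{gnr}.

\section*{Multiple orthogonal polynomials}

Measures $\vec\mu=(\mu_1,\ldots,\mu_d)$ with infinite compact supports form an \emph{Angelesco system} if the convex hulls of the supports are pairwise disjoint. For each $\n\in\Z_+^d$ there is then a unique monic polynomial $P_\n$ of degree $|\n|\ddd n_1+\cdots+n_d$ such that
\[
\int x^kP_\n(x)d\mu_i(x)=0,\qquad 0\le k<n_i,\quad 1\le i\le d.
\]
It factors into monic polynomials $P_{\n,1}\cdots P_{\n,d}$, where $P_{\n,i}$ has $n_i$ simple zeroes in the $i$-th hull. With $\e_j$ denoting the standard basis vectors, it holds that \cite{va}
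\begin{equation}\label{rec}
xP_\n=P_{\n+\e_j}+b_{\n,j}P_\n+\sum_{i=1}^da_{\n,i}P_{\n-\e_i},\qquad 1\le j\le d,
\end{equation}
where $a_{\n,i}>0$ if $n_i>0$ and $a_{\n,i}=0$ otherwise.

Gonchar and Rakhmanov \cite{gr} described the distribution of the zeroes as $\n/|\n|\to\vc$. They discovered the \emph{pushing effect}: the zeroes may fill only a part of the support, and this part depends on $\vc$. For analytic weights, the limits of the coefficients were computed in \cite{ady1,ady2} on the basis of the Riemann--Hilbert analysis of \cite{ya1}, see also \cite{ak,ya2}. Strong asymptotics of $P_\n$ under sufficient conditions of Szeg\H{o} type were obtained in \cite{ap,ady3}, and the underlying results on varying weights were extended in \cite{dy2}. We know of no earlier condition on an Angelesco system that is both necessary and sufficient for a rate of convergence of its coefficients.

There are three obstacles. First, the terms of the natural sum rule have no fixed sign. Second, the coefficients solve an overdetermined system of difference equations, so one cannot truncate them as in \cite{ks}. Third, in the presence of pushing, the limiting coefficients correspond to a proper part of the support, and the rest of the measure has to be controlled.

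\section*{Jacobi matrices on trees}

Let $\mathcal T$ be the rooted tree whose vertices are the finite lattice paths that start at $(1,\ldots,1)$ and have steps $\e_1,\ldots,\e_d$. If the last step of $Y$ goes from $\n$ to $\n+\e_j$, set $V_Y\ddd b_{\n,j}$ and $W_Y\ddd a_{\n,j}$. The Jacobi matrix of \cite{ady1,dy} is
\[
(\mathcal Jf)_Y\ddd V_Yf_Y+W_Y^{1/2}f_{Y_{(p)}}+\sum_{X:\,X_{(p)}=Y}W_X^{1/2}f_X,
\]
where $Y_{(p)}$ is the parent of $Y$. The convention at the root plays no role below.

Square summability along a random branch entered the spectral theory on trees in \cite{de}, as a sufficient condition for the preservation of the absolutely continuous spectrum. We choose a branch by moving from $\n$ to $\n+\e_j$ with probability $n_j/|\n|$. This is P\'olya's urn, and its position on every level $|\n|=N$ is uniformly distributed. Equivalently, one picks a probability vector $\vc$ uniformly at random and then makes independent steps $\e_j$ with probabilities $c_j$.

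\part{Square summability of the recurrence coefficients}\label{p1}

In this part we describe the limiting coefficients and state the main results.

\section{Definitions and basic properties}

\subsection{Conditions on $\vec\mu$}
Fix $d\ge2$ and non-degenerate closed intervals $\Delta_1,\ldots,\Delta_d$, numbered from left to right. Throughout the paper, we assume that
\begin{itemize}
\item the set $\mathcal E_i\ddd\supp\mu_i\setminus\Delta_i$ has no accumulation points outside $\Delta_i$;
\item the convex hulls $H_i$ of the sets $\Delta_i\cup\supp\mu_i$ are pairwise disjoint.
\end{itemize}
Every Angelesco system qualifies if $\Delta_i$ is the convex hull of $\supp\mu_i$, as in \cite{dy}. We abbreviate $N\ddd|\n|$ and write $\|\cdot\|$ for the Euclidean and $\ell^2$ norms. For a measure $\sigma$, we set $U^\sigma(z)\ddd-\int\log|z-x|d\sigma(x)$ and $\widehat\sigma(z)\ddd\int(z-x)^{-1}d\sigma(x)$.

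\subsection{Equilibrium measures}
A \emph{direction} is a vector $\vc\in(0,1)^d$ with $\sum c_i=1$. We use the following facts from \cite{gr,ya1}, see also \cite[Section~2]{ady3}. There are unique measures $\omega_i$ of mass $c_i$ on $\Delta_i$ such that, with $\omega\ddd\sum\omega_i$, the function $U^{\omega_i}+U^\omega$ is constant on $\supp\omega_i$ and larger on the rest of $\Delta_i$. Each support is an interval $\Delta_{\vc,i}$ that depends continuously on $\vc$. The density $\omega_i'$ is positive inside it. Near an endpoint $\gamma$, it is comparable either to $|x-\gamma|^{-1/2}$ or to $|x-\gamma|^{1/2}$, and we call $\gamma$ \emph{hard} or \emph{soft}, respectively. Hard endpoints are endpoints of $\Delta_i$. The directions with no soft endpoints form a non-empty open set.

Since the logarithmic energy is positive definite, signed measures $\sigma_i$ of zero mass and finite energy, with sum $\sigma$, satisfy
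\begin{equation}\label{PD}
\sum_i\int(U^{\sigma_i}+U^\sigma)d\sigma_i\le0\quad\Longrightarrow\quad\sigma_1=\cdots=\sigma_d=0.
\end{equation}

\subsection{Riemann surface}
Glue $d$ copies of $\overline\C$ to a zeroth one, the $i$-th copy crosswise along $\Delta_{\vc,i}$. The resulting surface has genus zero. It is uniformized by a rational function
\[
z=Z(\chi)\ddd\chi+\sum_iA_iM_i(\chi),\qquad M_i(\chi)\ddd\frac1{\chi-B_i},
\]
where $A_i=A_{\vc,i}$ are positive and $B_i=B_{\vc,i}$ increase with $i$. These constants are the limits of $a_{\n,i}$ and $b_{\n,i}$ for analytic weights \cite{ady1}.

The branches of $Z^{-1}$ satisfy $\chi_0(z)=z+O(1/z)$ and $\chi_i(z)=B_i+A_i/z+O(z^{-2})$ at infinity, and $\chi_0$ maps the upper half-plane $\C_+$ into itself. On $\Delta_{\vc,i}$, the boundary values $\chi_{0+}$ and $\chi_{i+}$ from $\C_+$ are complex conjugate. The critical points $p_\gamma$ of $Z$ are real and simple, and their images are the $2d$ endpoints $\gamma$. Since $\Im Z=\Im\chi\,(1-\sum A_i|M_i|^2)$, the non-real solutions of
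\begin{equation}\label{oval}
\sum_iA_i|M_i(\chi)|^2=1
\end{equation}
are the points $\chi_{0+}(x)$ with $x$ interior to one of the intervals, and their conjugates.

Put $\lambda_{jj}\ddd\log A_j$ and $\lambda_{ij}\ddd\log|B_i-B_j|$ for $i\ne j$. The product $\prod_{k=0}^d(\chi_k-B_j)$ is constant. Hence there are signed measures $\omega_i^{(j)}$ on $\Delta_{\vc,i}$, with sum $\omega^{(j)}$, such that
\begin{equation}\label{omj}
U^{\omega_i^{(j)}}=\log|\chi_i-B_j|-\lambda_{ij},\qquad U^{\omega^{(j)}}=-\log|\chi_0-B_j|.
\end{equation}
The mass of $\omega_i^{(j)}$ is $1$ if $i=j$ and $0$ otherwise. By \eqref{PD}, $\omega_i=\sum_jc_j\omega_i^{(j)}$. Set
\[
\W_i\ddd U^{\omega_i}+U^\omega+\sum_jc_j\lambda_{ij}=\sum_jc_j\log\left|\frac{\chi_i-B_j}{\chi_0-B_j}\right|.
\]
This function vanishes on $\Delta_{\vc,i}$, strictly decreases in $|\Im z|$, and is strictly convex on real intervals outside $\supp\omega$. It is negative immediately beyond a hard endpoint of $\Delta_{\vc,i}$. Its derivative vanishes at a soft endpoint, so it is positive on the whole part of $H_i$ beyond such an endpoint.

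Finally, $\widehat\omega=(\Omega/Z')\circ\chi_0$, where $\Omega\ddd\sum c_jM_j$. The behavior of $\omega'=-\pi^{-1}\Im\widehat\omega_+$ at the endpoints therefore means that
\begin{equation}\label{signs}
(\Omega Z'')(p_\gamma)>0\ \ (\gamma\text{ hard}),\qquad
\Omega(p_\gamma)=0,\ \ (\Omega/Z')'(p_\gamma)<0\ \ (\gamma\text{ soft}).
\end{equation}

\begin{Def}
A direction is \emph{non-resonant} if $\W_i(E)\ne0$ for all $i$ and all $E\in\mathcal E_i$. It is \emph{regular} if, in addition, the soft endpoints of each $\Delta_{\vc,i}$ are interior to $\Delta_i$.
\end{Def}

If $\supp\mu_i\subseteq\Delta_i$ for all $i$, every direction is non-resonant. In all cases, regular directions form an open set of full measure, see Lemma~\ref{l:reg} further below.

\section{Main results}

For $\n\in\mathbb N^d$, define $\delta_\n=\delta_\n(\vc)\in\R^{2d}$ to be the vector with components
\[
u_i(\n)\ddd\log(a_{\n,i}/A_{\vc,i}),\qquad v_i(\n)\ddd b_{\n,i}-B_{\vc,i}.
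\]
The model potentials $V^0,W^0$ on $\mathcal T$ are obtained from $V,W$ by replacing $b_{\n,j}$ and $a_{\n,j}$ with $B_{\n/N,j}$ and $A_{\n/N,j}$. They depend only on the intervals $\Delta_i$.

\begin{Thm}\label{t:main}
The following statements are equivalent.
\begin{itemize}
\item[(a)] Each $\mu_i$ satisfies the Killip--Simon conditions \eqref{KS} on $\Delta_i$.
\item[(b)] For every compact set $\mathcal K$ of regular directions,
\[
\sum_{\n:\ \n/N\in\mathcal K}N^{1-d}\,\|\delta_\n(\n/N)\|^2<\infty.
\]
\item[(c)] For almost every direction $\vc$,
\begin{equation}\label{tube}
\sum_{\n:\ \|\n-N\vc\|\le R}\|\delta_\n(\vc)\|^2<\infty\quad\text{for all }R>0.
\end{equation}
\item[(d)] Along almost every branch of $\mathcal T$,
\[
\sum_Y\big(|V_Y-V_Y^0|^2+|W_Y-W_Y^0|^2\big)<\infty.
\]
\end{itemize}
\end{Thm}

By \cite{ks}, statement (a) is itself an $\ell^2$ condition on the coefficients along the coordinate axes. Thus square summability propagates from the axes into the lattice and back.

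We deduce Theorem~\ref{t:main} from a finer result about a single direction. Let
\[
S(\vc)\ddd\sum_{\n:\ \|\n-N\vc\|\le N^{1/3}}N^{-(d-1)/3}\,\|\delta_\n(\vc)\|^2.
\]
Up to bounded factors, we average $\|\delta_\n\|^2$ over the points of level $N$ near the ray, and then sum over $N$.

\begin{Thm}\label{t:dir}
Let $\vc$ be a non-resonant direction. Then $S(\vc)<\infty$ if and only if, for every $i$,
\begin{equation}\label{KSc}
\int_{\Delta_{\vc,i}}\log\mu_i'(x)\,\frac{\prod_{\gamma\ \rm hard}|x-\gamma|^{1/2}}{\prod_{\gamma\ \rm soft}|x-\gamma|^{1/2}}\,dx>-\infty,\qquad
\sum_{\gamma\ \rm hard}\ \sum_{E}|E-\gamma|^{3/2}<\infty.
\end{equation}
Here $\gamma$ runs over the endpoints of $\Delta_{\vc,i}$, and $E$ over the points of $\mathcal E_i$ beyond $\gamma$. If there are no soft endpoints, these conditions are also equivalent to \eqref{tube}.
\end{Thm}

The exponents in \eqref{KSc} are opposite to those of $\omega_i'$. At a soft edge, where the zeroes are sparse, the full Szeg\H{o} condition is required, while the measure beyond that edge is irrelevant.

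\begin{Exa}
Let $d=2$, $d\mu_2=dx$ on $\Delta_2$, and $d\mu_1=\exp(-|x-x_0|^{-1/2})dx$ on $\Delta_1$, where $x_0$ is interior to $\Delta_1$. Statements (a)--(d) hold. However, $S(\vc)=\infty$ precisely when $\Delta_{\vc,1}$ ends at $x_0$.
\end{Exa}

\begin{Rem}
The necessity of \eqref{KSc} is proved for resonant directions as well. We do not treat marginal directions, in which some $c_i$ vanish. When soft endpoints are present, we do not know whether \eqref{KSc} implies the non-averaged bound \eqref{tube} for each individual $\vc$.
\end{Rem}

\section{Appendix to Part~\ref{p1}}

Here we let $A_i,B_i$ vary freely near their actual values, so that $p_\gamma$ and $\gamma=Z(p_\gamma)$ become functions of these parameters. Define the vector fields
\[
\X_\gamma\ddd\sum_i\big(A_iM_i^2(p_\gamma)\,\partial_{A_i}+M_i(p_\gamma)\,\partial_{B_i}\big).
\]
The next lemma is a form of the variational formulas of Loewner and Rauch.

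\begin{Lem}\label{l:var}
The $2d$ endpoints are local coordinates, and $\X_\gamma=Z''(p_\gamma)\,\partial/\partial\gamma$. If $\gamma$ and $\tilde\gamma$ are soft, then $\X_{\tilde\gamma}[\Omega(p_\gamma)]$ equals $Z''(p_\gamma)(\Omega/Z')'(p_\gamma)$ for $\tilde\gamma=\gamma$ and zero otherwise. Moreover, $\X_{\tilde\gamma}\W_i(z)=0$ for $z\notin\supp\omega$.
\end{Lem}
\begin{proof}
Write $p=p_{\tilde\gamma}$ and $\X=\X_{\tilde\gamma}$. The identities $(\chi-p)M_i(\chi)M_i(p)=M_i(p)-M_i(\chi)$ and $\sum A_iM_i^2(p)=1$ give
\[
\X Z=\frac{Z'}{\chi-p},\qquad \X\Omega=\left(\frac{\Omega-\Omega(p)}{\chi-p}\right)'.
\]
Evaluating the first formula at $p_\gamma$ proves the first claim. For soft endpoints, write $\Omega=\varpi Z'$ and differentiate the equation $Z'(p_\gamma)=0$ to get
\[
\X[\Omega(p_\gamma)]=(\X\Omega-\varpi\,\X Z')(p_\gamma)=\varpi'(p_\gamma)\,(\X Z)(p_\gamma).
\]
Finally, for fixed $z$ we have $\X\chi_k=-1/(\chi_k-p)$. Hence $\X\log(\chi_k-B_j)=-M_j(p)/(\chi_k-p)$, and the last claim follows from $\Omega(p)=0$.
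\end{proof}

\begin{Lem}\label{l:reg}
Regular directions form an open set of full measure. On this set, $A_{\vc,i}$, $B_{\vc,i}$, and the endpoints are smooth in $\vc$, and every soft endpoint has non-zero gradient.
\end{Lem}
\begin{proof}
Interior endpoints stay soft under small changes of $\vc$, and hard ones stay hard by \eqref{signs}. The sign properties of $\W_i$ show that, locally in $\vc$, only finitely many $E\in\mathcal E_i$ can be its zeroes. This proves openness.

Now consider the directions with a prescribed pattern of soft endpoints. By Lemma~\ref{l:var} and the implicit function theorem, the equations $\Omega(p_\gamma)=0$ locally determine these endpoints as smooth functions of $\vc\in(0,\infty)^d$, homogeneous of degree zero. The gradient of $\gamma$ is a non-zero multiple of $(M_j(p_\gamma))_j$. By the same lemma, the $j$-th partial derivative of $\W_i(E)$ is $\log|(\chi_i(E)-B_j)/(\chi_0(E)-B_j)|$, which vanishes for at most one $j$. Thus the irregular directions lie on countably many smooth hypersurfaces.
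\end{proof}

\part{Sum rules}\label{p2}

In this part we fix a direction $\vc$ and construct a function $\Phi(\n)$ on the lattice. Its increments are expressed through the nearby recurrence coefficients, and its values are comparable to the quantities in \eqref{KSc}.

\section{Definitions and basic properties}

Write $\nabla_jF(\n)\ddd F(\n+\e_j)-F(\n)$ and $D_{ij}(\n)\ddd b_{\n,i}-b_{\n,j}$. Set
\[
h_{\n,i}\ddd\int x^{n_i}P_\n\,d\mu_i,\quad
m_{\n,i}\ddd\frac{\int x^{n_i}P_{\n-\e_i}\,d\mu_i}{h_{\n-\e_i,i}},\quad
\Sigma_k(\n)\ddd\frac1k\sum_{P_\n(x)=0}x^k.
\]

\begin{Lem}\label{l:inc}
For $i\ne j$ it holds that
\begin{align*}
\nabla_j\log|h_{\n-\e_j,j}|&=\log a_{\n,j}, & \nabla_j\log|h_{\n-\e_i,i}|&=\log|D_{ij}(\n-\e_i)|,\\
\nabla_jm_{\n,i}&=a_{\n,i}/D_{ij}(\n-\e_i), & \textstyle\sum_k\nabla_jm_{\n,k}&=b_{\n,j},\\
\nabla_j\Sigma_1(\n)&=b_{\n,j}, & \nabla_j\Sigma_2(\n)&=\textstyle\frac12b_{\n,j}^2+\sum_ka_{\n,k}.
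\end{align*}
The quantities $a_{\n,i}$, $b_{\n,i}$, and $1/D_{ij}(\n)$ are bounded.
\end{Lem}
\begin{proof}
By \eqref{rec}, $P_{\n+\e_j}-P_{\n+\e_i}=D_{ij}(\n)P_\n$. Integrating this against $x^{n_i}d\mu_i$ and $x^{n_i+1}d\mu_i$ gives the second and third identities. The first and fourth follow by integrating \eqref{rec} against $x^{n_j-1}d\mu_j$ and $x^{n_j}d\mu_j$. For the last two, expand at infinity the logarithm of
\begin{equation}\label{ric}
r_{\n,j}\ddd\frac{P_{\n+\e_j}}{P_\n}=z-b_{\n,j}-\sum_i\frac{a_{\n,i}}{r_{\n-\e_i,i}}.
\end{equation}
By induction, $\Im r_{\n,j}\ge\Im z$ in $\C_+$. So the zeroes of $P_\n$ and $P_{\n+\e_j}$ interlace, and $\nabla_j\Sigma_1,\nabla_j\Sigma_2$ are bounded. If $j<i$, then $r_{\n,j}>0>r_{\n,i}$ in the gap to the right of $H_j$, and both functions have derivative at least $1$ there. Their difference $D_{ij}(\n)$ is therefore at least the length of this gap.
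\end{proof}

The operators $\nabla_j$ commute, so Lemma~\ref{l:inc} contains the consistency conditions of \cite{va}. Put
\[
\theta_{jj}\ddd u_j,\qquad\theta_{ij}(\n)\ddd\frac{(v_i-v_j)(\n-\e_i)}{B_i-B_j}\quad(i\ne j),\qquad\varsigma\ddd\sum_kA_ku_k.
\]
The linearization of these conditions at the constant coefficients $A_i,B_i$ is
\begin{equation}\label{lin}
\nabla_iv_j=\nabla_jv_i,\quad\nabla_i(B_jv_j+\varsigma)=\nabla_j(B_iv_i+\varsigma),\quad\nabla_ju_i=\nabla_i\theta_{ij}\qquad(i\ne j).
\end{equation}
We write this system as $\mathcal L(u,v)=0$. The actual deviations satisfy
\begin{equation}\label{lin2}
(\mathcal L\delta)_\n=O(\bar\delta_\n^2),\qquad\bar\delta_\n\ddd\max_{\|\m-\n\|\le2}\|\delta_\m\|.
\end{equation}

\section{The spectral side}

Let $\epsilon>0$ be a small number, to be fixed below, and let
\[
\Theta\ddd-\chi+\epsilon\Theta_1,\quad\Theta_1\ddd\sum_{\gamma\ \rm soft}\frac1{\chi-p_\gamma},\quad s_i\ddd-A_i\Theta_1'(B_i),\quad t_i\ddd-\Theta_1(B_i).
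\]
Define measures $\eta_i$ on $\Delta_{\vc,i}$, with sum $\eta$, by
\[
\pi\eta_i'\ddd-\Im\Theta(\chi_{0+})=\Im\chi_{0+}\Big(1+\epsilon\sum_{\gamma\ \rm soft}|\chi_{0+}-p_\gamma|^{-2}\Big).
\]
This density is comparable to the weight in \eqref{KSc}. Comparing the jumps and the behavior at infinity gives $\widehat\eta=z+\Theta(\chi_0)$ and $\widehat\eta_i=\Theta(B_i)-\Theta(\chi_i)$. In particular, $\eta_i$ has mass $A_i+\epsilon s_i$. On $H_i$, the function
\[
F_i(x)\ddd U^\eta(x)+U^{\eta_i}(x)+x^2/2-(B_i+\epsilon t_i)x-\ell_i
\]
has derivative $\Re(\Theta(\chi_i)-\Theta(\chi_0))$. We can thus choose the constant $\ell_i$ so that $F_i=0$ on $\Delta_{\vc,i}$. Immediately beyond a hard endpoint, $F_i(x)$ is comparable to $|x-\gamma|^{3/2}$.

Near a soft endpoint $\gamma$, there is a conformal coordinate $\zeta$ with $\zeta(\gamma)=0$ and $\W_i=2\Re\zeta^{3/2}$. It is real on $\R$ and negative inside $\Delta_{\vc,i}$. In terms of $s=\sqrt\zeta$, the formula for $F_i'$ gives
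\begin{equation}\label{soft}
F_i=\Re\big(-k_1s+k_3s^3+O(s^5)\big),\qquad d\eta_i=\frac{k_1+3k_3y^2+O(y^4)}{2\pi}\,dy\quad(\zeta=-y^2,\ y>0).
\end{equation}
Here $k_1>0$. Also $k_3>0$ for small $\epsilon$, since this is so for $\epsilon=0$.

We now set $\Phi\ddd\Phi_0+\epsilon\Phi_1+\sum\ell_in_i$, where
\begin{align*}
\Phi_0(\n)&\ddd\sum_i\big(A_i\log|h_{\n-\e_i,i}|+B_im_{\n,i}\big)-\Sigma_2(\n),\\
\Phi_1(\n)&\ddd\sum_i\big(\tfrac12s_i\log|h_{\n-\e_i,i}h_{\n,i}|+t_im_{\n,i}\big).
\end{align*}
Let $w_{\n,i}\ddd\pm P_\n/P_{\n,i}$, with the sign that makes it positive on $H_i$. Then $p_{\n,i}\ddd|h_{\n,i}|^{-1/2}P_{\n,i}$ is the orthonormal polynomial of degree $n_i$ for $w_{\n,i}d\mu_i$. Put
\[
f_{\n,i}\ddd\big(p_{\n,i}\sqrt{w_{\n,i}}\big)^{-1},\qquad d\nu_{\n,i}\ddd f_{\n,i}^{-2}\,d\mu_i.
\]
The function $f_{\n,i}$ is meromorphic around $H_i$, its square is rational, and $\nu_{\n,i}$ is a probability measure.

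\begin{Prop}\label{p:spec}
We have $\Phi(\n)=\Psi(\n)+O(1+\|\delta_\n\|)$, where
\[
\Psi(\n)\ddd\sum_i\Big(\int\log f_{\n,i}^2\,d\eta_i-\sum_{P_{\n,i}(x)=0}F_i(x)\Big).
\]
\end{Prop}
\begin{proof}
Since $\log f_{\n,i}^2=\log|h_{\n,i}|-\log|P_\n P_{\n,i}|$, the definition of $F_i$ gives
\[
\Psi(\n)=\sum_i\Big((A_i+\epsilon s_i)\log|h_{\n,i}|+(B_i+\epsilon t_i)\sum_{P_{\n,i}(x)=0}x+\ell_in_i\Big)-\Sigma_2(\n).
\]
By orthogonality, the inner sum equals $m_{\n+\e_i,i}-\int x\,d\nu_{\n,i}$. It remains to use Lemma~\ref{l:inc}.
\end{proof}

\section{The coefficient side}

\begin{Prop}\label{p:flux}
There are translation invariant linear forms $l_j$ and quadratic forms $q_j$ in the variables $\delta_\m$, $\|\m-\n\|\le2$, such that
\[
\nabla_j\Phi(\n)=\epsilon\,l_j(\n;\delta)+q_j(\n;\delta)+O\big(\min\{\bar\delta_\n^2,\bar\delta_\n^3\}\big).
\]
If there are no soft endpoints, then $l_j=0$. For smooth $\varphi$ on $\R^d$ and finitely supported $y:\Z^d\to\R^{2d}$,
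\begin{equation}\label{parts}
\Big|\sum_{\n,j}c_j\varphi(\n+\e_j/2)\,l_j(\n;y)\Big|\le C\sum_\n\|y_\n\|\max_{\|x-\n\|\le3}\|\operatorname{Hess}\varphi(x)\|.
\end{equation}
\end{Prop}
\begin{proof}
Suppose first that the coefficients equal $A_i,B_i$. By \eqref{omj}, the increments of $\log|h_{\n-\e_i,i}|$, $m_{\n,i}$, and $\Sigma_2$ in Lemma~\ref{l:inc} then become $\lambda_{ij}$, $\int x\,d\omega_i^{(j)}$, and $\frac12\int x^2d\omega^{(j)}$. Since $U^{\omega_i^{(j)}}+U^{\omega^{(j)}}=-\lambda_{ij}$ on $\Delta_{\vc,i}$, the constant term of $\nabla_j\Phi$ equals $-\sum_i\int F_i\,d\omega_i^{(j)}=0$.

Substitute $a_{\n,i}=A_ie^{u_i}$ and $D_{ij}(\n-\e_i)=(B_i-B_j)(1+\theta_{ij})$. One finds that $\nabla_j\Phi_0$ has no linear terms, and that its quadratic part is
\begin{equation}\label{q0}
q_j^0=-\tfrac12v_j^2+\sum_iA_i\big(\tfrac12\theta_{ij}^2-u_i\theta_{ij}\big).
\end{equation}
For $\Phi_1$, the consistency conditions allow us to write
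\[
\nabla_j\Phi_1=\frac{s_j}2\log(a_{\n,j}a_{\n+\e_j,j})+t_jb_{\n,j}+\sum_{i\ne j}\left(\frac{s_i}2\log\Pi_{ij}\pm(t_i-t_j)\sqrt{\frac{a_{\n,i}a_{\n+\e_j,i}}{\Pi_{ij}}}\right).
\]
Here the sign is that of $i-j$, $\Pi_{ij}\ddd D_{ij}(\n-\e_i)D_{ij}(\n)$, and we use the representation $2D_{ij}(\m)=b_{\m,i}+b_{\m+\e_j,i}-b_{\m,j}-b_{\m+\e_i,j}$. Let $l_j$ and $q_j^1$ be the linear and quadratic parts of this expression, and let $q_j\ddd q_j^0+\epsilon q_j^1$. The expansion follows from Taylor's formula and the bound $|\nabla_j\Phi|\le C(1+\bar\delta_\n)$.

On arbitrary constant coefficients $A_i,B_i$, with $s_i,t_i$ kept fixed, $\sum c_j\nabla_j\Phi_1$ equals
\[
\mathcal H\ddd\sum_jc_j\Big(\sum_is_i\lambda_{ij}+t_jB_j+\sum_{i\ne j}\frac{(t_i-t_j)A_i}{B_i-B_j}\Big).
\]
With $M_i$ evaluated at $p_\gamma$, we have $\X_\gamma\lambda_{ij}=M_iM_j$ and $\X_\gamma(A_i/(B_i-B_j))=A_iM_i^2M_j$. Hence
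\begin{equation}\label{dH}
\X_\gamma\mathcal H=\Omega(p_\gamma)\Upsilon(p_\gamma),\qquad\Upsilon\ddd\sum_i(s_iM_i+t_iA_iM_i^2).
\end{equation}
At the actual parameters $\Upsilon=\Theta_1Z'$, because both sides vanish at infinity and have the same principal parts. So $\Upsilon(p_\gamma)=0$ at hard endpoints, while $\Omega(p_\gamma)=0$ at soft ones. Thus $d\mathcal H=0$, that is, $\sum c_jl_j$ annihilates constants.

Assign the position $\m$ to $u_i(\m)$ and the position $\m+\e_i/2$ to $v_i(\m)$. Then $l_j(\n;\cdot)$ is symmetric about $\n+\e_j/2$. Expand $\varphi$ in \eqref{parts} about the position of each variable. The terms of order zero cancel because $d\mathcal H=0$, and those of order one cancel by symmetry.
\end{proof}

The form \eqref{q0} is indefinite. The key fact is that $\sum c_jq_j$ becomes negative once the consistency conditions are taken into account.

\begin{Prop}\label{p:gard}
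For each small $\epsilon>0$ there are $\kappa,C>0$ such that
\[
\sum_{\n,j}c_jq_j(\n;y)\le-\kappa\|y\|^2+C\|\mathcal Ly\|^2,\qquad y\in\ell^2(\Z^d;\R^{2d}).
\]
\end{Prop}
\begin{proof}
We pass to the Fourier transform, so that the $j$-th shift becomes multiplication by $\zeta_j$, $|\zeta_j|=1$. Let $Q^0$ and $Q^1$ be the Hermitian symbols of $\sum c_jq_j^0$ and $\sum c_jq_j^1$. We evaluate them on non-zero solutions $(u,v)\in\C^{2d}$ of \eqref{lin}.

\emph{Case 1: $\vec\zeta\ne(1,\ldots,1)$.} The first equation says that $v$ is proportional to $(\zeta_j-1)_j$. Suppose $v=0$ and choose $j$ with $\zeta_j\ne1$. The third equation gives $u_i=0$ for $i\ne j$. Now take any $k\ne j$. If $\zeta_k\ne1$, the same equation gives $u_j=0$. If $\zeta_k=1$, the second equation gives $\varsigma=0$, and again $u_j=0$.

So we may assume that $v_j=\zeta_j-1$. The second equation then yields $\tilde\chi\in\C$ with $\varsigma=(\zeta_j-1)(\tilde\chi-B_j)$ for all $j$. If $\varsigma=0$, exactly one $\zeta_i$ differs from $1$, and the third equation fails for this $i$. Therefore $\chi\ddd\tilde\chi+\varsigma\ne\tilde\chi$ and $\zeta_j=(\chi-B_j)/(\tilde\chi-B_j)$. At least two real points are equidistant from $\chi$ and $\tilde\chi$, so $\tilde\chi=\bar\chi$. Dividing the solution by $\varsigma$ and using the third equation, we get
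\[
v_j=\overline{M_j},\qquad\theta_{ij}=M_i\overline{M_j},\qquad u_i=|M_i|^2,\qquad M_i=M_i(\chi).
\]
The definition of $\varsigma$ turns into \eqref{oval}, which implies $Z'(\chi)=2\ic\Im\chi\sum A_i|M_i|^2M_i$. Consequently,
\[
Q^0=-\Re\Big(\overline\Omega\sum_iA_i|M_i|^2M_i\Big)=\frac{|Z'|^2\Im(\Omega/Z')}{2\Im\chi}=-\frac{\pi|Z'(\chi)|^2\,\omega'(Z(\chi))}{2|\Im\chi|}<0.
\]

\emph{Case 2: $\vec\zeta=(1,\ldots,1)$.} Now every vector is a solution. We use the basis $\{\X_\gamma\}$, for which $u_i=M_i^2$, $v_i=M_i$, and $\theta_{ij}=M_iM_j$ with $M_i=M_i(p_\gamma)$. Put $\tilde M_i=M_i(p_{\tilde\gamma})$ and $\Lambda=\sum A_iM_i\tilde M_i$. Polarization of \eqref{q0} gives
\[
2q_j^0(\X_\gamma,\X_{\tilde\gamma})=(\Lambda-1)M_j\tilde M_j-\tilde M_j\sum_iA_iM_i^2\tilde M_i-M_j\sum_iA_i\tilde M_i^2M_i.
\]
If $\gamma\ne\tilde\gamma$, the two sums equal $\pm(1-\Lambda)/(p_{\tilde\gamma}-p_\gamma)$ and the expression vanishes. If $\gamma=\tilde\gamma$, it equals $-M_jZ''(p_\gamma)$. Thus $Q^0$ is diagonal with entries $-\frac12(\Omega Z'')(p_\gamma)$. By \eqref{signs}, it is non-positive, and its kernel is spanned by the $\X_\gamma$ with soft $\gamma$. The form $2Q^1$ is the Hessian of $\mathcal H$ at its critical point. By \eqref{dH} and Lemma~\ref{l:var}, on this kernel it is diagonal with entries $Z''(p_\gamma)^2(\Omega/Z')'(p_\gamma)<0$.

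The pairs consisting of a frequency and a unit solution form a compact set. We have shown that $Q^0\le0$ on it, and that $Q^1<0$ wherever $Q^0=0$. Hence $Q^0+\epsilon Q^1<0$ on this set for small $\epsilon>0$. By compactness again, subtracting a large multiple of $\|\mathcal L(\vec\zeta)(u,v)\|^2$ makes the symbol uniformly negative definite. Plancherel's theorem finishes the proof.
\end{proof}

From now on, $\epsilon$ is fixed so that this proposition holds and $k_3>0$ in \eqref{soft}.

\section{Summation along paths}

We localize Proposition~\ref{p:gard} by a slowly varying weight, in the spirit of Kato's local smoothing argument \cite{ka}. Write $x\in(0,\infty)^d$ as $x=t\vc+t^{1/3}\xi$, where $\sum\xi_i=0$. Take a smooth compactly supported function $\phi(\xi)\ge0$ with $\int\phi^4d\xi_1\cdots d\xi_{d-1}=1$, and put
\[
\psi(x)\ddd t^{-(d-1)/6}\phi^2(\xi).
\]
Choose $\xi$ at random with density $\phi^4$, and round the curve $t\mapsto t\vc+t^{1/3}\xi$ to the nearest lattice point. For large $t$, this almost surely gives a path $\n^{(N)}$, $|\n^{(N)}|=N$, with steps $\e_j$. If $\pi_{\n,j}$ is the probability that it steps from $\n$ to $\n+\e_j$, then for large $N_0<N_1$,
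\begin{equation}\label{tele}
\E\,\Phi(\n^{(N_1)})-\E\,\Phi(\n^{(N_0)})=\sum_{N_0\le|\n|<N_1}\sum_j\pi_{\n,j}\nabla_j\Phi(\n).
\end{equation}

\begin{Lem}\label{l:sum}
{\rm(1)} If $S(\vc)<\infty$ and $\phi$ is supported in $\|\xi\|\le1/4$, then $\E\,\Phi(\n^{(N)})$ is bounded.

{\rm(2)} There is $\tau>0$ with the following property. If $\|\delta_\n\|\le\tau$ for all $\n$ within distance $10d$ of $\supp\psi\cap\{t\ge N_0\}$, then
\[
\frac\kappa2\sum_{N_0\le|\n|<N_1}\psi^2(\n)\|\delta_\n\|^2\le C+\E\,\Phi(\n^{(N_0)})-\E\,\Phi(\n^{(N_1)}).
\]
\end{Lem}
\begin{proof}
Let $\varepsilon_\n\ddd N^{-(d-1)/6-2/3}$ within distance $10d$ of $\supp\psi$, and $\varepsilon_\n\ddd0$ elsewhere. Then $\sum\varepsilon_\n^2\le C\sum_NN^{-4/3}<\infty$.

The number $\pi_{\n,j}$ is the flux of the field $\psi^2\cdot(\vc+\frac13t^{-2/3}\xi)$ through the unit face orthogonal to $\e_j$ and centered at $\n+\e_j/2$. Over bounded distances, $\phi$ changes by $O(N^{-1/3})$. Hence, for $x$ at a bounded distance from $\n$ and any $\tau>0$,
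\begin{gather*}
\|\operatorname{Hess}\psi^2(x)\|+|\pi_{\n,j}-c_j\psi^2(\n+\e_j/2)|\le C\varepsilon_\n(\psi(\n)+\varepsilon_\n),\\
|\psi(x)-\psi(\n)|\le\tau\psi(\n)+C_\tau\varepsilon_\n.
\end{gather*}
Under either hypothesis, a bounded number of levels contributes $O(1)$ to each of the sums below, so the truncation at $N_0$ and $N_1$ is harmless. By \eqref{parts}, the linear terms contribute $O\big(1+\sum\varepsilon_\n(\psi(\n)+\varepsilon_\n)\bar\delta_\n\big)$ to \eqref{tele}. Claim (1) now follows from Proposition~\ref{p:flux} and the Cauchy--Schwarz inequality.

For (2), let $y_\n\ddd\psi(\n)\delta_\n$ on the levels $N_0\le N<N_1$, and $y_\n\ddd0$ elsewhere. The above estimates show that \eqref{tele} equals $\sum c_jq_j(\n;y)+O(\tau\|y\|^2+C_\tau)$. Together with \eqref{lin2}, they also give $\|\mathcal Ly\|^2\le C\tau^2\|y\|^2+C_\tau$. Apply Proposition~\ref{p:gard} and take $\tau$ small.
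\end{proof}

\part{Proofs of the main results}\label{p3}

It remains to relate $\Psi$ to the measures and to verify the smallness required in Lemma~\ref{l:sum}(2).

\section{Varying weights}

We shall use four standard facts.
\begin{itemize}
\item[(F1)] Suppose a function is harmonic in a disk centered on a line and is bounded by the $(-K)$-th power of the distance to that line. Then it is bounded in the concentric disk of half the radius by a constant depending only on $K$ and the radius.
\item[(F2)] If analytic functions with uniformly bounded imaginary parts converge locally uniformly in $\C_+$, their boundary values converge weakly in $L^2_{\rm loc}(\R)$.
\item[(F3)] Cauchy transforms of measures of bounded total variation are bounded in weak $L^1(\R)$.
\item[(F4)] For a fixed bounded compactly supported $\varphi\ge0$, the integral $\int\varphi\log\sigma'\,dx$ is weak$^*$ upper semicontinuous in $\sigma$, see \cite[Section~5]{ks}.
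\end{itemize}

When $\n$ and $i$ are clear, we write $p,w,f,\nu$ without subscripts. Let $x_k$ be the zeroes of $p$. For the measure $w\,d\mu_i$, let $p_-$ be the preceding orthonormal polynomial, $\mathsf a$ be the Jacobi parameter that links $p_-$ and $p$, and $\varkappa_k=1/(\mathsf a\,p_-p')(x_k)$ be the Christoffel numbers. Note that $\mathsf a$ is at most the length of $H_i$. The Schur complement formula gives
\[
G(z)\ddd\int\frac{d\nu(x)}{x-z}=-\frac1{g_-(z)+g_+(z)},\qquad g_-\ddd-\frac{\mathsf a\,p_-}p,
\]
where $g_\pm$ are Herglotz--Nevanlinna functions. Up to a linear term with bounded coefficients, each is a Cauchy transform of a measure of bounded mass on $H_i$.

\begin{Lem}\label{l:res}
It holds that $\sum_k|\operatorname{res}_{x_k}f|\le C$, uniformly in $\n$.
\end{Lem}
\begin{proof}
On $H_i$, the function $1/w$ is a product of factors $1/|x-y|$ with $y\notin H_i$. It is thus a positive mixture of real exponentials, and its even derivatives are non-negative. Markov's formula for the remainder of the Gauss quadrature gives $\sum\varkappa_k/w(x_k)\le\mu_i(\R)$. The residues have moduli $\mathsf a\varkappa_k|p_-(x_k)|w(x_k)^{-1/2}$, and $\sum\varkappa_kp_-^2(x_k)=1$. Apply the Cauchy--Schwarz inequality.
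\end{proof}

We call a sequence of multi-indices with $N\to\infty$ and $\n/N\to\vc$ \emph{balanced} if, for all $i$,
\[
\frac1N\sum_{P_{\n,i}(x)=0}\varphi(x)\to\int\varphi\,d\omega_i\quad\text{for continuous }\varphi,\qquad\frac1N\log|h_{\n,i}|\to\sum_jc_j\lambda_{ij}.
\]
In this case $N^{-1}\log|f|^2\to\W_i$ in $L^1_{\rm loc}(\R)$, and uniformly on compact sets that stay away from the zeroes. By the principle of descent, both $p^2w$ and $(p')^2w$ are at most $\exp(-N\W_i+o(N))$ on $H_i$. Lemma~\ref{l:res} and the bound $\nu(\{E\})\le1$ now give the following.
\begin{itemize}
\item[(Z)] The zeroes of $P_{\n,i}$ accumulate only where $\W_i\le0$. Every $E\in\mathcal E_i$ with $\W_i(E)<0$ attracts a zero.
\end{itemize}

\begin{Lem}\label{l:rec}
Let $J\subseteq\Delta_{\vc,i}$ be a closed interval that contains no soft endpoint, and let $\lambda\in\C_+$. Along a balanced sequence, the measures
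\[
\varrho_\lambda\,dx\ddd\frac{f^2\,\Im\lambda}{\pi|g_-+\lambda|^2}\,dx
\]
converge to $\mu_i$ on continuous test functions supported in a neighborhood of $J$.
\end{Lem}
\begin{proof}
The Gauss quadrature, applied to $(p^2(z)-p^2(x))/(x-z)$, gives
\[
I(z)\ddd f^2\Big(G+\frac1{g_-+\lambda}\Big)=\frac1w\left(\int\frac{w\,d\mu_i}{x-z}+\sum_k\frac{\varkappa_k}{z-x_k}+\frac1{p(\lambda p-\mathsf ap_-)}\right).
\]
The poles of the last two terms at $x_k$ cancel. Hence, near $H_i$, the boundary value of $\pi^{-1}\Im I$ is $d\mu_i-\varrho_\lambda dx$.

Choose an open interval $J'\supset J$, away from the other $H_k$, on which $\W_i\le0$. Let $\varphi\ge0$ be continuous with compact support in $J'$. Let $\varphi_N$ be its convolution with $\sqrt{\tau N/\pi}\,e^{-\tau Nz^2}$. On either side of $\supp\varphi$, choose a point $x_\pm$, depending on $\n$, such that
\[
|f(x_\pm)|\le e^{o(N)},\qquad\int_0^1|G(x_\pm+\ic y)|dy\le N.
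\]
This is possible by the $L^1$ convergence above and the uniform local area integrability of $G$. We can keep $x_\pm$ in a fixed compact subset of $J'$, at distance at least $2y_0>0$ from $\supp\varphi$.

Integrate $\varphi_NI$ around the rectangle with base $[x_-,x_+]$ and height $y_0$. Since $|f(x+\ic y)|$ decreases in $y>0$, the vertical sides give exponentially small contributions. So does the top side if $\tau$ is small, because $\W_i<0$ there. Thus $\int_{x_-}^{x_+}\varphi_N(d\mu_i-\varrho_\lambda dx)\to0$. As $\varphi_N\ge0$ and $\varphi_N\to\varphi$ uniformly on $\R$, this shows first that the masses of $\varrho_\lambda dx$ are locally bounded in $J'$, and then the convergence.
\end{proof}

\section{Sufficiency}

We start with an auxiliary convergence statement. Its three steps draw on the equilibrium argument of \cite{gr}, the reflectionless limits of \cite{re}, and the boundary value problem for ratios in \cite{alr}.

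\begin{Lem}\label{l:conv}
Let $\vc$ be non-resonant, and let each $\log\mu_i'$ be locally integrable in the interior of $\Delta_{\vc,i}$. Then every sequence with $N\to\infty$ and $\n/N\to\vc$ is balanced, and $\delta_\n\to0$ along it.
\end{Lem}
\begin{proof}
We pass to subsequences freely. Below, $J$ is any closed interval in the interior of $\Delta_{\vc,i}$.

\emph{Step 1.} Let $\sigma_i$ be the limit of the zero counting measures of $P_{\n,i}$ divided by $N$. It is supported on $\Delta_i$, since any two zeroes are separated by a point of $\supp\mu_i$. Let $L_i<\infty$ be the limit of $N^{-1}\log|h_{\n,i}|$, and put $\widetilde\W_i\ddd U^{\sigma_i}+U^\sigma+L_i$. Jensen's inequality and $\nu(J)\le1$ give $\int_J\log f^2dx\ge-C_J$. Hence $L_i$ is finite and $\widetilde\W_i\ge0$ a.e.\ on $\Delta_{\vc,i}$. Lemma~\ref{l:res} and the principle of descent give $\widetilde\W_i\le0$ on $\supp\sigma_i$. In particular, $\sigma_i$ has finite energy, and
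\[
\sum_i\int(\widetilde\W_i-\W_i)\,d(\sigma_i-\omega_i)\le0.
\]
By \eqref{PD}, $\sigma_i=\omega_i$. Then $\widetilde\W_i=\W_i$, so the sequence is balanced.

\emph{Step 2.} Denote the limits of $\nu,G,g_\pm$ by $\nu^*,G^*,g_\pm^*$. The measure $\nu^*$ vanishes where $\W_i>0$. Let $E\in\mathcal E_i$ and $\W_i(E)<0$. Near $E$, the function $fG=w^{-1/2}\int pw\,d\mu_i/(x-z)$ can have a pole only at $E$, and its residue is $-\mu_i(\{E\})/f(E)$. There are at most two zeroes of $p$ near $E$, so $fG\to0$ on a suitable small circle around $E$. Hence $\nu^*(\{E\})=0$. By non-resonance, $\supp\nu^*\subseteq\Delta_{\vc,i}$.

Almost everywhere on $J$ we have $\pi\mu_i'/f^2=\Im g_+/|g_-+g_+|^2$. Lemma~\ref{l:rec}, (F2), and (F4) give
\begin{multline*}
\int_J\log\frac{\Im\lambda}{|g_-^*+\lambda|^2}\,dx\le\liminf\int_J\log\frac{\pi\mu_i'}{f^2}\,dx\\
\le\limsup\int_J\log\frac{\pi\mu_i'}{f^2}\,dx\le\int_J\log\frac{\Im g_+^*}{|g_-^*+g_+^*|^2}\,dx.
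\end{multline*}
By subdividing $J$, we may let $\lambda$ be a step function. Taking the supremum replaces the first integrand with $\log(1/(4\Im g_-^*))$. On the other hand, $4\Im g_-^*\Im g_+^*\le|g_-^*+g_+^*|^2$, with equality only if $g_+^*=-\overline{g_-^*}$. So equality holds a.e., and $G^*$ is purely imaginary a.e.\ on $\Delta_{\vc,i}$. By the exponential representation of $G^*$, the measure $\nu^*$ is the arcsine distribution on $\Delta_{\vc,i}$. Moreover,
\begin{equation}\label{flim}
\int_J\log f^2dx\to\int_J\log\frac{2\pi\mu_i'}{\Im G^*}\,dx.
\end{equation}

The function $G^*$ has no zeroes in $\C\setminus\Delta_{\vc,i}$. The function $G/p$ is analytic off $\supp\mu_i$ and has at most simple poles on $\mathcal E_i$. The argument principle and (Z) now describe the zeroes of $p$ away from $\Delta_{\vc,i}$. Each $E\in\mathcal E_i$ with $\W_i(E)<0$ attracts exactly one, and there are no other limit points.

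\emph{Step 3.} Fix $j$. Steps 1 and 2 also apply to the sequence $\n+\e_j$. By interlacing, the ratios $P_{\n+\e_j,i}/P_{\n,i}$ have bounded arguments in $\C_+$. Their limits $R_i$ are analytic and zero-free in $\C\setminus\Delta_{\vc,i}$. The function $\upsilon_i\ddd\log|R_i|+U^{\omega_i^{(j)}}$ is harmonic in $\overline\C\setminus\Delta_{\vc,i}$ and vanishes at infinity. It has a bounded conjugate, so it is the Poisson integral of its boundary values. Subtracting \eqref{flim} for the two sequences and using (F2), we get
\[
\upsilon_i+\sum_k\upsilon_k=\lim\log|h_{\n+\e_j,i}/h_{\n,i}|-\lambda_{ij}\quad\text{a.e.\ on }\Delta_{\vc,i}.
\]
Thus the boundary values of $\upsilon_i$ are real analytic, and $\upsilon_i$ is the potential of a signed measure of zero mass and finite energy. By \eqref{PD}, all $\upsilon_i$ vanish. Hence $r_{\n,j}\to\chi_0-B_j$ and $a_{\n+\e_j,j}\to A_j$. Since the sequence was arbitrary, $\delta_\n\to0$.
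\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dir}: sufficiency]
Assume \eqref{KSc}. Since $\nu$ is a probability measure, Jensen's inequality gives $\int\log f^2d\eta_i\ge\int\log\mu_i'\,d\eta_i-C$. By Lemma~\ref{l:conv} and (Z), the zeroes beyond a soft endpoint tend to it, and $F_i\le0$ there by \eqref{soft}. Beyond a hard endpoint, the $k$-th farthest zero is no farther than the $k$-th farthest point of $\mathcal E_i$. Therefore, if $N$ is large and $\n/N$ is close to $\vc$, then $\Phi(\n)\ge-C\,T(\vc)$, where
\[
T(\vc)\ddd1+\sum_i\int\log^-\mu_i'\,d\eta_i+\sum_{\gamma\ \rm hard}\sum_E|E-\gamma|^{3/2}.
\]
Take $\phi>0$ on $\|\xi\|\le1$. Lemmas~\ref{l:conv} and~\ref{l:sum}(2) yield
\begin{equation}\label{quant}
S(\vc)\le C\,T(\vc)<\infty.
\end{equation}
The constant in \eqref{quant} depends on $\vec\mu$, but it can be chosen uniformly for $\vc$ near a regular direction $\vc_0$ to which Lemma~\ref{l:conv} applies. Indeed, all the objects of Part~\ref{p2} depend continuously on $\vc$ there, and Lemma~\ref{l:conv} and (Z) are needed only at $\vc_0$.

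If there are no soft endpoints, we prove \eqref{tube} by repeating the proof of Lemma~\ref{l:sum}(2) with other paths. Round the lines $t\vc+\xi$, where $\xi$ has density $c_\tau e^{-2\tau\|\xi\|}$, and start each path at the level $\lceil N_0+\|\xi\|^3\rceil$. Write $\rho_\n=\|\n-N\vc\|$. Let $\psi^2(\n)=c_\tau e^{-2\tau\rho_\n}$ if $N\ge N_0+\rho_\n^3$, and $\psi(\n)=0$ otherwise. Then $\pi_{\n,j}=(c_j+O(\tau))\psi^2(\n)$ and $\psi(\m)=(1+O(\tau))\psi(\n)$ for nearby $\m$, except on the set $N\le N_0+C(1+\rho_\n)^3$. On that set, $e^{-2\tau\rho_\n}$ is summable. There are no linear terms. Finally, $\Phi$ is bounded below on the paths and is $O(1+\|\xi\|^3)$ at their starting points. We conclude that $\sum\psi^2(\n)\|\delta_\n\|^2<\infty$, which implies \eqref{tube}.
\end{proof}

\section{Necessity}

We first recover the asymptotics of the polynomials from the coefficients. The tool is contraction in the hyperbolic metric, as used on trees in \cite{fhs}.

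Let $z$ lie in a bounded subset of $\C_+$, and let $y=\Im z$. The functions $r_j\ddd\chi_0-B_j$ solve \eqref{ric} with the constant coefficients $A_i,B_i$. Let $\mathsf d_\n$ be the largest of the hyperbolic distances in $\C_+$ between $r_{\n,j}(z)$ and $r_j(z)$. All these points have imaginary parts at least $y$ and moduli at most $C/y$. It follows that $|\log(r_{\n,j}/r_j)|\le\mathsf d_\n\le C/y$ and
\begin{equation}\label{hyp}
\mathsf d_\n\le Cy^{-2}\|\delta_\n\|+(1-y^2/C)\max_i\mathsf d_{\n-\e_i}.
\end{equation}
Indeed, $r\mapsto-1/r$ is an isometry, and taking a sum does not increase the largest distance, by the Schwarz--Pick lemma. Adding $z$ contracts distances by the factor $1-y^2/C$ on $\{|r|\le C/y\}$. Changing the coefficients costs at most $Cy^{-2}\|\delta_\n\|$.

\begin{Lem}\label{l:asy}
Let $S(\vc)<\infty$ and let $\phi$ be as in Lemma~\ref{l:sum}{\rm(1)}. Then any sequence of points with $N\to\infty$ that the random paths can visit is balanced. Moreover, for some $K$ and uniformly on bounded sets,
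\begin{equation}\label{sqrtN}
\log|f_{\n,i}(z)|^2=N\W_i(z)+o(\sqrt N)\,|\Im z|^{-K}.
\end{equation}
\end{Lem}
\begin{proof}
Iterate \eqref{hyp} a number of times equal to a small multiple of $N^{1/3}$. The indices $\m$ involved stay in the region that defines $S(\vc)$, and
\[
\mathsf d_\n\le Cy^{-2}\sum_k(1-y^2/C)^k\sum_{\|\m-\n\|\le k}\|\delta_\m\|+Cy^{-7}N^{-1}.
\]
By the Cauchy--Schwarz inequality, the sum of $|\m|^{-(d-1)/3}\|\delta_\m\|$ over the first $2N$ levels of that region is $o(\sqrt N)$. Since $\pi_{\n,j}\le CN^{-(d-1)/3}$, summation along the paths gives $\E\,\Gamma_{\n^{(N)}}=o(\sqrt N)y^{-K}$, where
\[
\Gamma_\n\ddd\log P_\n-\sum_jn_j\log r_j.
\]
Two visited points of level $N$ are $O(N^{1/3})$ steps apart, and each step changes $\Gamma_\n$ by $O(1/y)$. So the estimate holds for every visited $\n$. By \eqref{omj}, $\Gamma_\n$ is a sum of $d$ functions, the $i$-th of which is analytic off $H_i$ and vanishes at infinity. By (F1) in the gaps and Cauchy's formula, each of them obeys the same estimate.

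In the same way, Lemma~\ref{l:inc} shows that the expectation of $\log|h_{\n,i}|-\sum_jn_j\lambda_{ij}$ is $o(\sqrt N)$. The increments of this quantity are bounded above. Furthermore, a visited point of level $N$ lies coordinatewise between any visited points of levels $N\pm\lceil CN^{1/3}\rceil$. Hence this estimate also holds for every visited $\n$. It remains to recall that $\n=N\vc+O(N^{1/3})$.
\end{proof}

\begin{Lem}\label{l:nec}
Suppose that $\Psi$ is bounded below along a balanced sequence. If there are soft endpoints, assume also \eqref{sqrtN}. Then \eqref{KSc} holds.
\end{Lem}
\begin{proof}
Consider a soft endpoint, with its coordinate $\zeta$. Lemma~\ref{l:edge} further below applies to the functions $f$. Its hypotheses (i), (ii), and (iv) follow from Lemma~\ref{l:res}, (Z), and \eqref{sqrtN}. Hypothesis (iii) follows from Lemma~\ref{l:rec}, (F3), and H\"older's inequality. By \eqref{soft}, near the endpoint we have $d\eta_i\ge k_1dy/(2\pi)$ inside $\Delta_{\vc,i}$ and $-F_i\le k_1\sqrt\zeta$ outside. So, for large $N$, the contribution of $\{\zeta>-\rho^2\}$ to $\Psi$ is at most
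\[
C\int_0^\rho\log^+|f|\,dy-\frac{k_1}\pi\int_0^\rho\log^-|f|\,dy+k_1\sum_{\zeta(x_k)>0}\sqrt{\zeta(x_k)}\le C,
\]
with $C$ independent of the small number $\rho$.

Let $J_i^\rho$ be the rest of $\Delta_{\vc,i}$. Since $f^2=\pi|g_-+\ic|^2\varrho_\ic$, Lemma~\ref{l:rec}, (F3), and (F4) give
\[
\limsup\int_{J_i^\rho}\log f^2d\eta_i\le\int_{J_i^\rho}\log\mu_i'\,d\eta_i+C,
\]
again with $C$ independent of $\rho$.

Beyond each hard endpoint, fix a short interval on which $F_i>0$ and $\W_i<0$. The number of zeroes farther out is bounded. By (Z), every mass point $E$ in these intervals attracts a zero. Passing to the limit in $\Psi\ge-C$, we obtain
\[
\sum_i\Big(\int_{J_i^\rho}\log\mu_i'\,d\eta_i-\sum_EF_i(E)\Big)\ge-C.
\]
Since $\log^+\mu_i'$ is $\eta_i$-integrable, letting $\rho\to0$ gives \eqref{KSc}.
\end{proof}

\begin{Lem}\label{l:path}
Suppose $\vc$ has no soft endpoints. Let $\n^{(N)}$ be a path with steps $\e_j$ such that $\n^{(N)}/N\to\vc$ and $\sum_N\|\delta_{\n^{(N)}+\m}\|^2<\infty$ for every $\m\in\Z^d$, with undefined terms omitted. Then \eqref{KSc} holds.
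\end{Lem}
\begin{proof}
By \eqref{hyp}, $\mathsf d_\n\to0$ along the path. Together with Lemma~\ref{l:inc}, this shows that the path is balanced. Since $l_j=0$, Propositions~\ref{p:flux} and~\ref{p:spec} show that $\Psi$ is bounded on it. Apply Lemma~\ref{l:nec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dir}: necessity]
If $S(\vc)<\infty$, then $\E\,\Psi(\n^{(N)})$ is bounded by Lemma~\ref{l:sum}(1) and Proposition~\ref{p:spec}. On each level, choose a visited point with $\Psi\ge-C$, and apply Lemmas~\ref{l:asy} and~\ref{l:nec}. If there are no soft endpoints and \eqref{tube} holds, apply Lemma~\ref{l:path} to a path at a bounded distance from the ray.
\end{proof}

\section{Almost every direction and almost every branch}

\begin{proof}[Proof of Theorem~\ref{t:main}]
(a)$\Rightarrow$(b). Let $\mathcal K'$ be a compact neighborhood of $\mathcal K$ that consists of regular directions. For $\vc\in\mathcal K'$, the soft endpoints stay away from the endpoints of the intervals $\Delta_i$. By Lemma~\ref{l:reg}, their factors $|x-\gamma(\vc)|^{-1/2}$ are integrable in $\vc$, uniformly in $x$. Thus \eqref{quant}, \eqref{KS}, and Fubini's theorem give $\int_{\mathcal K'}S(\vc)\,d\vc<\infty$.

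For large $\n$ with $\n/N\in\mathcal K$, the directions with $\|\n-N\vc\|\le N^{1/3}$ have measure comparable to $N^{-2(d-1)/3}$. For them, $\delta_\n(\vc)=\delta_\n(\n/N)+O(N^{-2/3})$. Since $\sum N^{-4/3}<\infty$, statement (b) follows.

(b)$\Rightarrow$(c). The directions with $\|\n-N\vc\|\le R$ have measure $O(N^{1-d})$. For those in a compact set of regular directions, $\delta_\n(\vc)=\delta_\n(\n/N)+O(1/N)$. Hence the sum in \eqref{tube} is locally integrable on the regular set.

(b)$\Rightarrow$(d). The branch visits $\n$ with probability $O(N^{1-d})$. So the terms in (d) with $\n/N\in\mathcal K$ have a sum of finite expectation. Almost surely, $\n/N$ converges to a regular direction, and it remains to exhaust the regular set by compact sets.

(c)$\Rightarrow$(a). Directions without soft endpoints have positive measure, and for them \eqref{KSc} coincides with (a). Apply Lemma~\ref{l:path}.

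(d)$\Rightarrow$(a). There is a direction $\vc$ without soft endpoints such that the sum in (d) is almost surely finite for the walk with step probabilities $c_j$. The model coefficients are constant near $\vc$. The walk visits every point of $\mathbb N^d$ with positive probability, so the sum is almost surely finite for any starting point. Its terms are bounded, and therefore the sum of their conditional expectations is almost surely finite too, by L\'evy's form of the Borel--Cantelli lemma. This means that $\sum_N\|\delta_{\n^{(N)}}\|^2<\infty$. A translate of the walk by $\m$ is eventually a walk in $\mathbb N^d$ with the same step distribution. Hence almost every path satisfies the hypothesis of Lemma~\ref{l:path}.
\end{proof}

\section{Appendix to Part~\ref{p3}}

The zeroes beyond a soft endpoint enter $\Psi$ with a positive sign, so they could conceal a divergent Szeg\H{o} integral. The following lemma rules this out.

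\begin{Lem}\label{l:edge}
Let $f=f_N$ be zero-free meromorphic functions in a disk centered at $0$ that are real on $\R$ and have only real simple poles $\zeta_k$. Assume that
\begin{itemize}
\item[(i)] the sum of the moduli of the residues is bounded;
\item[(ii)] the positive poles tend to $0$ uniformly as $N\to\infty$;
\item[(iii)] $\int|f|^{1/2}d\zeta$ is bounded on each compact subinterval of the open negative radius;
\item[(iv)] $\big|\log|f(\zeta)|-N\Re\zeta^{3/2}\big|\le\Lambda_N|\Im\zeta|^{-K}$, where $K\in\mathbb N$ and $1\le\Lambda_N=o(\sqrt N)$.
\end{itemize}
Then there is $C$ such that, for every small $\rho$ and all $N\ge N(\rho)$,
\[
\int_0^\rho\log^+|f(-y^2)|\,dy\le C,\qquad\sum_{\zeta_k>0}\sqrt{\zeta_k}\le C+\frac1\pi\int_0^\rho\log^-|f(-y^2)|\,dy.
\]
\end{Lem}
\begin{proof}
\emph{Step 1.} Put $U(s)\ddd\log|f(s^2)|-N\Re s^3$ for $\Re s\ge0$. We claim that on the arc $|s|=\rho$,
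\begin{equation}\label{arc}
|U(s)|\le\frac{C_\rho\Lambda_N}{\Re s},\qquad U(s)\le C_\rho\Big(\Lambda_N\Re s+\log\frac1{\Re s}\Big).
\end{equation}
By (ii), (iv), and (F1), we have $|U|\le C_\rho\Lambda_N(\Re s)^{-K}$ near the arc. By symmetry, it suffices to consider a neighborhood of $\ic\rho$. In a right half-disk of small radius $r$ centered there, $U$ is the real part of an analytic function that obeys the same bound. Multiply this function by $(r^2+(s-\ic\rho)^2)^K$ and apply Cauchy's theorem. This gives
\[
\Big|\int_{\rho-r}^{\rho+r}\big(r^2-(y-\rho)^2\big)^KU(\ic y)\,dy\Big|\le C_\rho\Lambda_N.
\]
In view of (iii), $\int_J|U|\le C_\rho\Lambda_N$, where $J$ is the middle half of the diameter. Let $U_J$ be the Poisson integral of $U|_J$ in the right half-plane. The difference $U-U_J$ extends across $J$ by odd reflection. By (F1), it is $O(\Lambda_N\Re s)$ near $\ic\rho$. Moreover, $|U_J|\le C_\rho\Lambda_N/\Re s$, and $U_J\le C_\rho\log(1/\Re s)$ by (iii) and Jensen's inequality. This proves \eqref{arc}.

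\emph{Step 2.} It is enough to prove the first inequality of the lemma for one value of $\rho$. Let $\mathrm{Ai}$ be the Airy function and
\[
\mathcal A(\zeta)\ddd N^{-1/6}\,\mathrm{Ai}'\big((3N/2)^{2/3}(\zeta+N^{-1/2})\big).
\]
Its standard asymptotics give
\[
\log|\mathcal A(\zeta)|\le C-N\Re(\zeta+N^{-1/2})^{3/2}\le C-N\Re\zeta^{3/2}-\sqrt N\,\Re\sqrt\zeta.
\]
Here we used that $\Re\sqrt{\zeta+t}$ increases with $t$. In particular, $\mathcal A$ is bounded on the real diameter. By \eqref{arc} and $\Lambda_N=o(\sqrt N)$, the integral of $\log^+|\mathcal Af|$ over the circle $|\zeta|=\rho^2$ is bounded.

Write $\mathcal Af$ as the sum of its principal parts and an analytic function. By (i), the first term is a Cauchy transform of a measure of bounded total variation. Hence $\log^+$ of the second term has a bounded integral over the circle, and by subharmonicity this term is bounded for $|\zeta|\le\rho^2/4$. Now (F3) gives $\int_0^{\rho/2}\log^+|(\mathcal Af)(-y^2)|dy\le C$.

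On the negative radius, the Airy asymptotics show that $\log^-|\mathcal A|$ is at most $N(\zeta+N^{-1/2})_+^{3/2}$ plus a function bounded in $L^3(d\zeta)$. Both terms have bounded integrals against $|\zeta|^{-1/2}d\zeta$. The first inequality follows.

\emph{Step 3.} The map $\tau=s/(1-s^2/\rho^2)$ takes the right half-disk of radius $\rho$ onto the right half-plane, and $|d\tau|\le|ds|$ on the diameter. For $\zeta_k>0$, let $\tau_k$ be the image of $s_k\ddd\sqrt{\zeta_k}$. For large $N$, we have $s_k\le\tau_k\le2s_k<1/2$. Put $\mathcal B\ddd\prod(\tau-\tau_k)/(\tau+\tau_k)$. Let $\mathcal O$ be the outer function with $\log|\mathcal O|=\log^-|f|$ on the image of the diameter and $|\mathcal O|=1$ on the rest of the imaginary axis.

For $|s|\le\rho/2$, the Poisson kernel of the half-disk at a point $s'$ of the arc is at most $C_\rho\Re s\,\Re s'$. The Poisson--Jensen formula and \eqref{arc} thus give
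\[
-\log|\mathcal O\mathcal B|\le\log|f(s^2)|-N\Re s^3+C_\rho\Lambda_N\Re s.
\]
Consider $\mathcal F\ddd e^{-1/\tau}/(\mathcal O\mathcal B)$ and $\beta_k\ddd\lim_{\tau\to\tau_k}(\tau^2-\tau_k^2)\mathcal F$. Since $Ns^3+1/(4s)\ge\sqrt Ns$ for $s>0$, we get for $N\ge N(\rho)$ that
\[
|\beta_k|\le2|\operatorname{res}_{\zeta_k}f|\,\exp\big(-Ns_k^3+C_\rho\Lambda_Ns_k-1/\tau_k\big)\le2|\operatorname{res}_{\zeta_k}f|\,e^{-1/(2\tau_k)}.
\]
Hence $\sum|\beta_k|/\tau_k^2\le C$, with $C$ independent of $\rho$. The function $\mathcal F-\sum\beta_k/(\tau^2-\tau_k^2)$ is analytic and bounded in the half-plane, and its boundary values are at most $1+C$ in modulus. Therefore $|\mathcal F(1)|\le C$, which gives
\[
2\sum_ks_k\le-\log\mathcal B(1)\le C+\log|\mathcal O(1)|\le C+\frac2\pi\int_0^\rho\log^-|f(-y^2)|\,dy.\qedhere
\]
\end{proof}

\end{document}
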